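\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}\def\eps{\varepsilon}\def\K{\mathcal K}\def\T{\mathcal T}
\def\Ent{\operatorname{Ent}}

\title{Dynamic Nearest-Neighbor Searching Amid Smooth Homothets in $\R^3$ with Near-Linear Storage, and Its Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\R^3$ be a centrally symmetric convex semi-algebraic body whose boundary is $C^2$ and positively curved, and let $\K$ consist of $n$ homothets of $K$ of arbitrary sizes. We prove two sets of results, where $O^*(\cdot)$ suppresses a factor $n^\eps$ for any fixed $\eps>0$.
\begin{enumerate}
\item[(i)] With $O^*(n)$ storage and preprocessing, exact nearest-neighbor and intersection-detection queries on $\K$ take $O^*(1)$ time, and updates take $O^*(1)$ amortized time. The previous query bound with storage $s$ was $O^*(n/s^{1/3})$, and $O^*(n/s^{1/2})$ for Euclidean balls.
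\item[(ii)] Breadth-first and depth-first search in the intersection graph of $\K$ take $O^*(n)$ time. So do shortest-path trees and minimum spanning forests in proximity graphs of $n$ points under $\|\cdot\|_K$. The previous bound was $O^*(n^{3/2})$.
\end{enumerate}
The algorithms are deterministic and make no assumption on the spread or precision of the input.
\end{abstract}

\section{Introduction}

\paragraph{Problem statement.}
Fix a centrally symmetric convex body $K\subset\R^3$ that is semi-algebraic of constant complexity, and let $\|\cdot\|_K$ be the norm with unit ball $K$. We call $K$ \emph{smooth} if $\partial K$ is $C^2$ and has positive Gaussian curvature. Write $K(c,\rho)=c+\rho K$. The \emph{distance} between $K(c,\rho)$ and $K(c',\sigma)$ is $\|c-c'\|_K-\rho-\sigma$, and the two intersect exactly when it is nonpositive. We also allow negative sizes, which then serve as additive weights. For a set $\K$ of $n$ homothets we consider two problems.
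\begin{description}
\item[Proximity queries.] Maintain $\K$ under insertions and deletions, so that the member nearest to a query homothet can be found quickly. This also detects intersections.
\item[Graph searching.] Run the classical search algorithms on the intersection graph of $\K$, or on the $r_0$-\emph{proximity graph} of a point set, which joins the pairs at distance at most $r_0$. These graphs may have $\Theta(n^2)$ edges.
\end{description}
We work in the real RAM, where semi-algebraic problems of constant size are solved in constant time~\cite{BPR}.

\paragraph{Related work.}
In the plane, near-linear storage and polylogarithmic query and update times are available for very general distance functions~\cite{KMRSS}. In $\R^3$, Voronoi diagrams can have quadratic size, and the known exact structures trade storage against query time. For Euclidean points and balls, lifting to $\R^4$ and $\R^5$ gives query time $O^*(n/s^{1/2})$ with storage $s\in[n,n^2]$~\cite{AM95}. The exponent $4/3$ that results from this trade-off appears in the bounds for Euclidean minimum spanning trees~\cite{AESW,CZ} and for breadth-first search in ball graphs~\cite{KSS}. Erickson~\cite{Eri} showed that it is optimal for offline halfspace emptiness in $\R^5$, in a restricted model.

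Our starting point is the paper of Agarwal, Katz and Sharir~\cite{AKS}, which treats every strictly convex semi-algebraic $K$. Using shallow cuttings and the decomposition of envelopes in~\cite{AES}, they obtain query time $O^*(n/s^{1/3})$ and update time $O^*(s/n)$ with storage $s\in[n,n^3]$. From this they derive $O^*(n^{3/2})$-time graph algorithms.

\paragraph{Our results.}
For smooth bodies, no trade-off is needed.

\begin{theorem}\label{thm:main}
Let $K$ be smooth. A set of $n$ homothets of $K$ can be preprocessed in $O^*(n)$ time into a structure of size $O^*(n)$ that answers nearest-neighbor and intersection-detection queries in $O^*(1)$ time. Insertions and deletions take $O^*(1)$ amortized time.
\end{theorem}

Eppstein's reduction~\cite{Epp}, which costs polylogarithmically many nearest-neighbor operations per update, then gives:

\begin{corollary}\label{cor:bcp}
The closest pair between two sets of homothets of a smooth body can be maintained in $O^*(1)$ amortized time per update.
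\end{corollary}

\begin{theorem}\label{thm:graph}
Let $K$ be smooth.
(a) BFS and DFS in the intersection graph of $n$ homothets of $K$ take $O^*(n)$ time.
(b) For $n$ points and any $r_0\le\infty$, a shortest-path tree and a minimum spanning forest of the $r_0$-proximity graph, weighted by $\|\cdot\|_K$, can be computed in $O^*(n)$ time.
\end{theorem}

These bounds are optimal up to the factor $n^\eps$. The hidden constants are enormous. Our hypothesis on $K$ is stronger than that of~\cite{AKS}, and bodies with curvature degeneracies, such as the $\ell_4$ ball, remain open.

The proof never decomposes a Voronoi diagram. It shows that a sparse intersection relation between stored homothets (\emph{sites}) and queries can be covered by small canonical sets of sites, with very little overlap. We try to separate the intersecting pairs by the position and normal of their contact. When this fails, the queries, or symmetrically the sites, touch their partners along long common \emph{tracks}. Curvature forces such queries into a linear order, and a site can almost predict where in this order its neighbors lie (Section~\ref{sec:tracks}). Cutting along the order then duplicates few sites (Section~\ref{sec:label}). Section~\ref{sec:cover} turns this into a cover, and Section~\ref{sec:ds} builds the data structure.

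As in~\cite{AKS}, we use the star-shapedness of Voronoi cells. The requirement that tracks see each other's contacts in a consistent order resembles the mutually avoiding sets of Aronov et al.~\cite{Cross}. The dynamization follows~\cite{AM95,BS}.

\section{Ordering Queries Along Tracks}\label{sec:tracks}

\paragraph{Preliminaries.}
Sections~\ref{sec:tracks}--\ref{sec:cover} concern a local form of the problem. Let $g:\R^2\to\R$ be a $C^2$ semi-algebraic function of constant complexity whose Hessian satisfies $\|H(\xi)-I\|\le 1/100$ everywhere. A \emph{site} is a triple $p=(u,\rho,a)$ with $u\in\R^2$, $\rho\ge0$ and $a\in\R$. A \emph{query} is a triple $q=(v,\sigma,b)$ with $v\in\R^2$, $\sigma>0$ and $b\in\R$. Put
\[
\xi(p,q)=\frac{u-v}{\rho+\sigma},\qquad f_q(p)=b+(\rho+\sigma)\,g(\xi(p,q)).
\]
We say that $p$ and $q$ \emph{meet} if $a+f_q(p)<0$. In this section and the next, all sites have $\rho>0$. Sites and queries then play symmetric roles, up to replacing $g(\xi)$ by $g(-\xi)$.

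Both $\xi$ and $f_q$ depend on $p$ only through its \emph{base} $X=(u,\rho)$. We have $f_q(X)=b+G(X-V_q)$, where $V_q=(v,-\sigma)$ and $G(x,h)=h\,g(x/h)$ is convex and positively homogeneous.

Consider two queries $z=(v,\sigma,b)$ and $z'=(v',\sigma',b')$. Set $\Phi=f_z-f_{z'}$, $\kappa=\sigma'-\sigma$ and $w(\xi)=\kappa\xi+v'-v$. For $\xi=\xi(X,z)$ and $\xi'=\xi(X,z')$,
\begin{equation}\label{eq:w}
\xi-\xi'=\frac{w(\xi)}{\rho+\sigma'}=\frac{w(\xi')}{\rho+\sigma}.
\end{equation}
The derivative of $f_z$ in direction $(\dot u,\dot\rho)$ is $\langle\nabla g(\xi),\dot u-\xi\dot\rho\rangle+g(\xi)\dot\rho$. The gradient of this expression in $\xi$ is $H(\xi)(\dot u-\xi\dot\rho)$. Hence the derivative of $\Phi$ in that direction is
\begin{equation}\label{eq:der}
\int_0^1\langle H(\xi_t)(\dot u-\xi_t\dot\rho),\,\xi-\xi'\rangle\,dt,\qquad \xi_t=(1-t)\xi'+t\xi .
\end{equation}
If $\kappa\ne0$ and $\xi_o$ is the zero of $w$, then
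\begin{equation}\label{eq:prod}
\Phi(X)=\mathrm{const}+\kappa\,\gamma(X)\,|\xi-\xi_o|\,|\xi'-\xi_o|,\qquad 0.49\le\gamma(X)\le0.51 .
\end{equation}
To see this, integrate $dG$ from $X-V_z$ to $X-V_{z'}=X-V_z+\kappa(\xi_o,1)$. At parameter $t\in[0,1]$ the argument of $g$ is $\chi=\xi_o+(\xi-\xi_o)\frac{\rho+\sigma}{\rho+\sigma+t\kappa}$. The integrand is $\kappa$ times
\[
g(\chi)+\langle\nabla g(\chi),\xi_o-\chi\rangle=g(\xi_o)-(1\pm0.01)\,|\chi-\xi_o|^2/2,
\]
and $\int_0^1|\chi-\xi_o|^2dt=|\xi-\xi_o||\xi'-\xi_o|$.

\paragraph{Tracks.}
Fix an open convex cone $C\subset\R^2$ of angle at most $120^\circ$. Let $d$ be the unit vector on its bisector and $e$ a unit vector orthogonal to $d$. Write $\bar x=\langle d,x\rangle$, and write $x\prec y$ if $y-x\in C$. Note that $|x|\le2\bar x$ on $C$. Put $\Lambda=10^4$.

Let $k\ge3$. A \emph{track} is a query $z$ together with \emph{witnesses} $p_1(z),\dots,p_{k+2}(z)$, which are sites meeting $z$, and points $\zeta_0(z)\prec\dots\prec\zeta_k(z)$ in $\R^2$. A family $\T$ of tracks is \emph{coherent} if the following hold for all $z,z',z''\in\T$, with $\zeta_i=\zeta_i(z)$.
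\begin{enumerate}
\item[(T1)] $\zeta_{i-1}\prec\xi(p_i(z'),z)\prec\zeta_i$ for $1\le i\le k$.
\item[(T2)] The points $x=\xi(p_{k+1}(z'),z)$ and $y=\xi(p_{k+2}(z''),z)$ satisfy $\zeta_k\prec x\prec y$ and
$\bar y-\bar\zeta_0\ge\Lambda(\bar x-\bar\zeta_0)\ge\Lambda^2(\bar\zeta_k-\bar\zeta_0)$.
\end{enumerate}
Two tracks are \emph{separated} if no witness of either meets the query of the other. In that case $\Phi$ is negative at the witnesses of $z$ and positive at those of $z'$. Let
\[
W_z=\{X:\rho>0,\ \zeta_0(z)\prec\xi(X,z)\prec\zeta_k(z)\}.
\]
This set is convex, and it contains the bases of the first $k$ witnesses of every track in $\T$.

\begin{lemma}\label{lem:mono}
If $z,z'$ are separated tracks of a coherent family, then the derivative $\partial_e\Phi$ in direction $(e,0)$ has no zero in $W_z$.
\end{lemma}
\begin{proof}
Suppose that it vanishes at $X^*\in W_z$, and put $w^*=w(\xi(X^*,z))$. By \eqref{eq:w} and \eqref{eq:der}, $|\langle e,w^*\rangle|\le|w^*|/100$. Let $r=\bar\zeta_k-\bar\zeta_0$. For $X\in W_z$, the point $\xi(X,z)$ is within $2r$ of $\zeta_0$.

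First suppose that $|w^*|>400|\kappa|r$. Then $|w(\xi)-w^*|\le|w^*|/100$ throughout $W_z$. So $\xi-\xi'$ is everywhere within $2^\circ$ of $d$, or everywhere within $2^\circ$ of $-d$. Move along straight segments from $p_1(z)$ to $p_2(z')$ to $p_3(z)$. By (T1), both $\xi$ and $\xi'$ move in directions of $C$. Thus $\dot u-\xi_t\dot\rho\in C$ for $t=0,1$, and hence for all $t\in[0,1]$. By \eqref{eq:der}, $\Phi$ is monotone along the path. But its signs at the three points are $-,+,-$.

Now suppose that $|w^*|\le400|\kappa|r$. If $\kappa=0$, then $v=v'$ and $\Phi$ is constant, which is impossible. So $\xi_o$ exists, and $|\xi_o-\zeta_0|\le402r$. At a witness of index $k+1$ or $k+2$, of either track, (T2) gives $|\xi_o-\zeta_0|\le0.05(\bar\xi-\bar\zeta_0)$. It follows that $|\xi-\xi_o|\le3(\bar\xi-\bar\xi_o)$. The same inequality holds for $\xi'$, because $\xi'-\xi_o$ is a positive multiple of $\xi-\xi_o$. Therefore the product in \eqref{eq:prod} lies between $1$ and $9$ times $(\bar\xi-\bar\xi_o)(\bar\xi'-\bar\xi_o)$.

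From index $k+1$ to index $k+2$, the first of these two factors grows by a ratio of at least $0.9\Lambda$. The second one increases, by (T2) for $z'$. So $\Phi/\kappa$ is larger at both witnesses of index $k+2$ than at both witnesses of index $k+1$. This is impossible, since $\Phi$ takes both signs at each index.
\end{proof}

Fix a base $X_0$ common to all the sets $W_z$, and order $\T$ by $t(z)=\partial_ef_z(X_0)$, breaking ties arbitrarily. By the lemma, for separated tracks,
\begin{equation}\label{eq:order}
\text{on $W_z$, $f_z-f_{z'}$ increases along $(e,0)$ if $t(z)>t(z')$, and decreases otherwise.}
\end{equation}

\paragraph{Visibility.}
Let $Z$ be a set of at least three pairwise separated tracks of a coherent family. A track $z\in Z$ is \emph{visible at $X$ in $Z$} if the line $X+\R(e,0)$ contains a point of $W_z$ where $f_z<f_{z'}$ for all $z'\in Z\setminus\{z\}$. In particular, $z$ is visible at $p_1(z),\dots,p_k(z)$.

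Since $G$ is subadditive and homogeneous, $f_z-f_{z'}$ does not increase as a point moves straight towards $V_z$. Such a motion also stays in $W_z$ as long as $\rho>0$. Writing $\alpha_z(X)=\bar\xi(X,z)$, we conclude that
\[
z\text{ is visible at }X\iff\rho<h_z(\alpha_z(X)),
\]
for a semi-algebraic function $h_z$ with values in $[0,\infty]$. The complexity of $h_z$ depends on $|Z|$ but not on $k$.

\begin{lemma}\label{lem:vis}
All indices $i\le k$, except for a number bounded in terms of $|Z|$, have the following properties.
\begin{enumerate}
\item[(a)] For any two tracks $z,z'\in Z$, either $z'$ is visible at $p_i(z)$ or $z$ is visible at $p_i(z')$.
\item[(b)] For each $z\in Z$, at most two tracks have the property that removing that track from $Z$ makes $z$ visible at some $i$-th witness where it was not visible.
\end{enumerate}
\end{lemma}
\begin{proof}
(b) By \eqref{eq:order} and Helly's theorem on the line, $h_z$ is the minimum of the corresponding functions for the triples $\{z,z',z''\}\subseteq Z$. The first triple attaining the minimum changes boundedly many times as $\alpha$ varies. For all but boundedly many $i$, it is therefore constant on $(\bar\zeta_{i-1}(z),\bar\zeta_i(z))$. Removing a track outside this triple does not change $h_z$ there.

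(a) Fix $z,z'$ and write $\alpha=\alpha_z$, $\alpha'=\alpha_{z'}$. Call $i$ \emph{bad} if (a) fails for this pair. By (T1), both $\alpha$ and $\alpha'$ increase with the index of a witness, whichever track it belongs to. If $\alpha\equiv\alpha'$, then $h_z-h_{z'}$ takes both signs on the $i$-th interval for each bad $i$, and we are done.

Otherwise, \eqref{eq:w} gives
\[
\alpha-\alpha'=\frac{\omega(\alpha)}{\rho+\sigma'}=\frac{\omega(\alpha')}{\rho+\sigma}
\]
for a nonzero affine function $\omega$. Discard the at most one index whose $\alpha$-interval contains the zero of $\omega$. By symmetry, it suffices to treat the indices at which $\alpha>\alpha'$. At such points, $z$ is visible if and only if $\alpha'<\varphi(\alpha)$, and $z'$ is visible if and only if $\alpha>\psi(\alpha')$, where
\[
\varphi(\alpha)=\alpha-\frac{\omega(\alpha)}{h_z(\alpha)+\sigma'},\qquad
\psi(\alpha')=\alpha'+\frac{\omega(\alpha')}{h_{z'}(\alpha')+\sigma}.
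\]
Let $(x_i,x_i')$ and $(y_i,y_i')$ be the values of $(\alpha,\alpha')$ at $p_i(z)$ and $p_i(z')$. For bad $i$,
\[
x_i'<\varphi(x_i),\qquad x_i\le\psi(x_i'),\qquad y_i'\ge\varphi(y_i),\qquad y_i>\psi(y_i').
\]
After discarding boundedly many indices, the rest form boundedly many runs, over whose ranges $\varphi$ and $\psi$ are both monotone. If $i<i'$ are bad indices of one run, then
\[
\varphi(y_i)\le y_i'<x'_{i'}<\varphi(x_{i'})\qquad\text{and}\qquad \psi(y_i')<y_i<x_{i'}\le\psi(x'_{i'}).
\]
So both functions are nondecreasing on that run.

Let $i^-<i<i^+$ be bad indices of the run. Then $\varphi(x_i)$ and $\varphi(y_i)$ lie in $(x'_{i^-},y'_{i^+}]$, where $\psi$ is nondecreasing. Hence $\psi(\varphi(x_i))\ge x_i$ and $\psi(\varphi(y_i))<y_i$. Thus the semi-algebraic set $\{\alpha:\psi(\varphi(\alpha))\ge\alpha\}$ has a boundary point between $x_i$ and $y_i$. This can happen for only boundedly many $i$.
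\end{proof}

We can now show that a witness nearly determines the position of its track in the order.

\begin{theorem}\label{thm:predict}
For all $m,S$ there are $s,k$ with the following property. Let a probability distribution on a finite coherent family be given, and split the family into $S$ consecutive groups, each of probability at least $1/(2S)$. Suppose that two independent tracks are separated with probability at least $1-1/(ms^2)$. Then one can assign to every base a list of at most $12m+9$ groups so that:
\begin{itemize}
\item the list is determined by membership in $O(s^2)$ semi-algebraic sets, of complexity depending only on $s$;
\item for a random track $z$ and a uniform $i\le k$, the group of $z$ is on the list of $p_i(z)$ with probability at least $1-6/m$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $Z$ consist of $s$ independent tracks, where $m$ divides $s$, and let $z$ be a uniformly chosen member. The lists will depend only on $Z^-=Z\setminus\{z\}$, so by averaging we can fix $Z^-$ at the end.

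For a base $X$, let $z^*$ minimize $f_{z'}(X)$ over $z'\in Z^-$. Among the tracks visible at $X$ in $Z^-$, take the $2m+1$ closest to $z^*$ on each side in the order, and add $z^*$. The list of $X$ consists of their groups and the adjacent groups.

Choose $s$ large, and then $k$ large. With probability at least $1-3/m$, the tracks of $Z$ are pairwise separated, every group contains more than $m$ of them, and $i$ satisfies Lemma~\ref{lem:vis}. Condition on such a set $Z$ and index $i$, and put $X=p_i(z)$.

Cut $Z$ into blocks of $m$ consecutive tracks. By Lemma~\ref{lem:vis}(a), each block has at most one member at whose $i$-th witness no other member of the block is visible. So, with probability at least $1-1/m$, some $z'\ne z$ in the block of $z$ is visible at $X$ in $Z$, and hence in $Z^-$. The groups of $z$ and $z'$ are equal or adjacent.

No track $z''$ strictly between $z$ and $z^*$ is visible at $X$ in $Z$. Indeed, suppose that $t(z)<t(z'')<t(z^*)$, the other order being symmetric. Let $X'\in W_{z''}$ be the point on the line through $X$ that certifies visibility. The function $f_{z''}-f_z$ is positive at $X$ and negative at $X'$. By \eqref{eq:order}, $X$ lies after $X'$ in direction $e$. The function $f_{z^*}-f_{z''}$ is increasing and is positive at $X'$, so it is positive at $X$. This contradicts the choice of $z^*$.

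Every track between $z$ and $z^*$ that is visible at $X$ in $Z^-$ therefore became visible through the removal of $z$. By Lemma~\ref{lem:vis}(b), the expected number of such tracks is at most $2$. So there are at most $m$ of them with probability at least $1-2/m$. In that case at most $2m$ visible tracks lie between $z'$ and $z^*$, and the group of $z$ is on the list.
\end{proof}

\section{Labeling a Sparse Intersection Relation}\label{sec:label}

Fix unit linear forms $\ell_1,\ell_2,\ell_3$ on $\R^2$ whose kernels meet at angles of $60^\circ$. For each form $\ell$, draw a site as the decreasing line $y=\ell(u)-\rho x$, and a query as the increasing line $y=\ell(v)+\sigma x$. The two lines cross at abscissa $\ell(\xi(p,q))$. The six coordinates of the three crossing points form the \emph{location} of $(p,q)$.

Consider a finite bipartite graph whose vertices are sites and queries; distinct vertices may have equal coordinates. Each edge $pq$ comes with a site $\tilde p$ that meets $q$, and a query $\tilde q$ that meets $p$. In the application, $\tilde p$ and $\tilde q$ lie in the same small cells as $p$ and $q$. A distribution on the edges is \emph{$(\theta,b_0)$-sparse} if:
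\begin{enumerate}
\item[(S1)] Every semi-algebraic set of complexity at most $b_0$ separates $p$ from $\tilde p$ with probability at most $\theta$, and likewise for $q$ and $\tilde q$.
\item[(S2)] Every query vertex meets $\tilde p$ with probability at most $\theta$. Every site vertex meets $\tilde q$ with probability at most $\theta$.
\item[(S3)] Each coordinate of the location takes any given value with probability at most $\theta$.
\end{enumerate}

\begin{theorem}\label{thm:label}
For every $0<\eps<1/20$ there is a $b_0$ such that the following holds for infinitely many $T$. Given a $(T^{-11},b_0)$-sparse distribution, and weights on the site vertices summing to $1$, one can label some of the vertices so that:
\begin{itemize}
\item the sites with any one label have total weight at most $T^{-1/2}$;
\item the ends of a random edge have the same label with probability at least $T^{-6\eps}$.
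\end{itemize}
\end{theorem}

The rest of this section proves the theorem.

\paragraph{Parameters.}
Logarithms are binary. Choose $S$ so large that $m=\lceil\log S\rceil$ satisfies
\begin{equation}\label{eq:S}
1+\log(12m+9)+(7/m)\log S\le\eps\log S .
\end{equation}
Take $s,k$ from Theorem~\ref{thm:predict}, and let $b_0$ bound the complexity of the sets in that theorem and of halfspaces. Let $N$ be large in terms of $k$, and set
\[
j=\lceil5N/\eps\rceil,\qquad \eta=\frac1{50(j+1)^6},\qquad \delta=\frac{\eta}{4N^2},\qquad T=D^j,\qquad\theta=T^{-11}.
\]
The integer $D$ tends to infinity last, and the asymptotic notation refers to $D$. In particular, $\delta^{-6j}\le T^\eps$.

\paragraph{An entropy criterion.}
It suffices to construct a new random edge $pq$, together with a random label $L$, such that:
\begin{enumerate}
\item[(i)] no edge is more than $T^\eps$ times as likely as before;
\item[(ii)] every value of $L$ has probability at most $T^{-3/4}$;
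\item[(iii)] the conditional entropies satisfy $\Ent(L\mid p)+\Ent(L\mid q)\le4\eps\log T$.
\end{enumerate}
Indeed, let every vertex independently draw a label from the distribution of $L$ conditioned on that vertex. By Jensen's inequality, both ends of the new random edge draw $L$ with probability at least $T^{-4\eps}$. Fix an outcome of the draws that achieves this. Erase the fewer than $\sqrt T$ labels whose sites weigh more than $T^{-1/2}$. By (ii) this loses at most $T^{-1/4}$, and (i) gives the theorem. Note that the criterion is symmetric in sites and queries.

\paragraph{Boxes.}
Using (S3), split each of the six axes into $T$ intervals of probability at most $2/T$. Arrange them as the leaves of a $D$-ary tree of depth $j$. A \emph{box} is a product of six tree intervals. A \emph{child} of a box is obtained by replacing one of its intervals by a child interval. For a vertex $x$, let $\lambda_x(\beta)$ be the probability that the edge is incident to $x$ and located in the box $\beta$.

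Each edge $pq$ performs a walk, starting at the root box. It moves from $\beta$ to a child $\beta'$ containing its location, provided that $\lambda_x(\beta')\ge\delta\lambda_x(\beta)$ for both $x=p$ and $x=q$. The walk ends when some interval reaches depth $j$, or when no move is possible. In the latter case the edge is \emph{stuck}.

A walk has at most $6j$ moves, and boxes with the same vector of depths are disjoint. So, for a fixed depth vector,
\begin{equation}\label{eq:list}
\text{the edges at any one vertex have at most $\delta^{-6j}\le T^\eps$ distinct final boxes.}
\end{equation}

Suppose that an edge is stuck with probability at most $1/2$. Condition on not being stuck and on the most likely depth vector, an event of probability $\Omega(1)$. Let $L$ be the final box. Then (i)--(iii) hold. So assume from now on that an edge is stuck with probability more than $1/2$.

\paragraph{Thin forms.}
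Let $pq$ be stuck at $\beta$, and fix a form $\ell$. The child intervals cut the rectangle of $\beta$ that belongs to $\ell$ into $D\times D$ \emph{tiles}. A decreasing line and an increasing line cannot share two tiles that differ in both row and column. So the tiles met by the lines of both $p$ and $q$ lie in one row or one column. This row or column defines a child $\beta'$ that contains the location of $pq$.

Since the edge is stuck, $\lambda_x(\beta')<\delta\lambda_x(\beta)$ at some end $x$. We say that $\ell$ is \emph{thin at $x$}. If $\ell$ is thin at $q$, then the edges of $q$ in $\beta$ whose tile is met by the line of $p$ have total probability less than $\delta\lambda_q(\beta)$.

Two of the three forms are thin at the same end. By symmetry and the pigeonhole principle, there is an event $E$ of probability at least $2\eta$ on which the edge is stuck, its depth vector is fixed, and two fixed forms, say $\ell_1,\ell_2$, are thin at $q$.

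We may also assume that on $E$ the lines of $p$ and $\tilde p$ meet the same tiles. Indeed, these tiles are determined by the position of the line relative to $O(T^2)$ fixed grid points. By (S1), they differ with probability $O(T^2\theta)$.

\paragraph{From thin forms to tracks.}
Call a pair $(q,\beta)$ \emph{rich} if the edges of $E$ at $q$ with final box $\beta$ have probability at least $\eta\lambda_q(\beta)$. The rich pairs account for probability at least $\eta$. Draw a rich pair with probability proportional to its share of $E$. Then draw $N$ independent edges of $E$ that belong to this pair.

By thinness, with probability at least $1-2N^2\delta/\eta=1/2$, the site line of each drawn edge avoids the tiles of all the other drawn edges, in both forms. Condition on this event.

In each form, the $N$ tiles are distinct and lie along the increasing line of $q$. By the Erd\H{o}s--Szekeres theorem, at least $\sqrt N$ of the edges appear in the same order in both forms, after possibly negating $\ell_2$. Put $C=\{\ell_1>0,\ \ell_2>0\}$, a cone of angle $60^\circ$ or $120^\circ$. Call these edges alternately \emph{separators} and \emph{blocks}, beginning and ending with a separator. For each separator, choose a point of the line of $q$ in its tile, in each form. Let $\zeta\in\R^2$ be the point whose values $\ell_1(\zeta),\ell_2(\zeta)$ are the two chosen abscissas. These points form a $\prec$-chain.

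The \emph{span} of a run of consecutive blocks is the difference of $\bar\zeta$ between its two bounding separators. Cut the interior of a run into $2\Lambda+1$ subruns with equally many blocks. The subrun of least span is separated from the first or the last block of the run by at least $\Lambda$ times its span. Do this three times in a nested manner, ending with a run of $k$ blocks; this is possible for $N$ large. Two of the three distant blocks lie on the same side of the final run. After possibly negating both forms, they come after it.

Number the blocks of the final run $1,\dots,k$, and the two distant blocks $k+1$ and $k+2$. Their sites $\tilde p$, and the separator points of the final run, make $q$ into a track.

The \emph{pattern} of the track records the positions of its $N$ tiles within $\beta$, and all the combinatorial choices just made. There are $O(D^{4N})$ patterns. Condition on the most likely one. There are at most $T^6$ boxes $\beta$, so we may further condition on $\beta$ having probability at least $T^{-7}$.

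\emph{The tracks with a given $\beta$ form a coherent family.} They all have the same tiles. In each form, the line of a witness meets the tile of its own block and avoids the tiles of all separators. As the line is decreasing, the earlier separator tiles lie below it and the later ones lie above it. It therefore crosses the line of \emph{every} query $z$ of the family between the chosen points of $z$ in the two adjacent separator tiles. This gives (T1). Together with the choice of the spans, it also gives (T2).

The new random edge is block $i$ of the random track, for a uniform $i\le k$. Our conditioning has increased the probability of any edge by a factor $O(D^{4N})\le T^\eps$, so (i) holds. The same bound holds for each individual block, including $k+1$ and $k+2$.

\paragraph{The label.}
Choose $h$ with $T\le S^h<ST$. For each $\beta$, split its tracks into $S^h$ consecutive groups in the order of Section~\ref{sec:tracks}, keeping tracks with the same query together. By (S2), each query has conditional probability $O(T^{7+\eps}\theta)$. So the groups can be given probabilities within a factor of $2$ of one another. Let $L$ consist of $\beta$ and the index of the group, written as $h$ digits in base $S$. Then (ii) holds. Also $\Ent(L\mid q)\le\eps\log T$, by \eqref{eq:list}.

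Fix $\beta$ and a proper prefix of the digits. Conditioned on these, the probability of any edge is $O(T^{8+\eps})$ times its original probability. By (S2), two independent tracks are then separated with probability $1-o(1)$. So Theorem~\ref{thm:predict} applies, with the $S$ groups given by the next digit. By (S1), $p$ and $\tilde p$ receive the same list with probability $1-o(1)$.

Thus the next digit is on the list of $p$ with probability at least $1-7/m$. By \eqref{eq:S}, its entropy given $p$, $\beta$ and the prefix is at most $\eps\log S$. The chain rule and \eqref{eq:list} give
\[
\Ent(L\mid p)\le\eps\log T+h\eps\log S\le3\eps\log T .
\]
This proves (iii), and with it Theorem~\ref{thm:label}.\qed

\section{Canonical Covers}\label{sec:cover}

\paragraph{Tools.}
A set \emph{crosses} a cell if it intersects the cell but does not contain it. We use two known results.

The first is Matou\v{s}ek's partition theorem~\cite{Mat}, applied after linearization~\cite{AM94}. For every complexity bound there is a $c>0$ with the following property. A multiset of $n\ge M$ points in $\R^4$ can be split into parts of size between $n/M$ and $3n/M$, each enclosed in a semi-algebraic cell of constant complexity, so that every semi-algebraic set within the bound crosses $O(M^{1-c})$ cells. For constant $M$ this takes $O(n)$ time.

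The second is that the Hausdorff limits of a semi-algebraic family of compact subsets of a cube again form a semi-algebraic family~\cite{Bro,vdD}. In particular, limits of sets of bounded complexity have bounded complexity.

\paragraph{Covers.}
A \emph{cover} of a finite set $P$ of sites consists of:
\begin{itemize}
\item semi-algebraic \emph{regions} in the space of sites;
\item an assignment of each site of $P$ to a region containing it;
\item a family of sets of regions, called \emph{canonical sets}.
\end{itemize}
A query meets a region if it meets some point of it.

\begin{theorem}\label{thm:cover}
For every $0<\eps<1/20$ there are arbitrarily large $T$, and constants $M,b_1$ depending on $T$, such that every set $P$ of $n\ge M$ sites has a cover with at most $b_1$ regions, each of complexity at most $b_1$, satisfying:
\begin{enumerate}
\item[(C1)] At most $n/\sqrt T$ sites are assigned to the regions of any canonical set.
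\item[(C2)] Every region belongs to at most $T^{7\eps}$ canonical sets.
\item[(C3)] Every query that meets fewer than $n/M$ sites is \emph{served}: the regions that it meets belong to the union of at most $T^{7\eps}$ canonical sets.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $b_0$ and $T$ from Theorem~\ref{thm:label}. Take $c$ from the partition theorem, for a complexity bound that covers $b_0$ and the condition of meeting a given site or query. Put $M=\lceil T^{13/c}\rceil$. Call the queries in (C3) \emph{shallow}.

In Steps 1 and 2, $Q$ is a finite set of shallow queries, and $P$ and $Q$ are \emph{generic}. This means that all sizes are positive, and that distinct pairs in $P\times Q$ differ in every coordinate of their locations. In these steps all cells are restricted to positive sizes.

\emph{Step 1: serving half of the queries.} Give $Q$ arbitrary rational weights, represented by multiplicities. Apply the partition theorem with parameter $M$ to $P$ and to $Q$.

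The \emph{type} of a site consists of its part and the set of query cells that it meets. The type of a query is defined symmetrically. There are $M^{O(1)}$ types, since they are determined by $O(M)$ constant-complexity conditions in $\R^4$. The region of a site type consists of all the points of its cell that meet exactly the prescribed query cells.

Choose one representative of each type occurring in $P$ or $Q$. Join representatives $p$ and $q$ if each meets the cell of the other, and choose $\tilde p,\tilde q$ in those cells accordingly. If a query of $Q$ meets a region, then the two types are joined. So it suffices to cover the edges of this graph by canonical sets.

A shallow query cannot meet every point of a site cell, so it meets only $O(M^{1-c})$ site cells. A query cell contains a shallow query, so fewer than $n/M$ sites meet all of its points. Hence the average site meets $O(M^{1-c})$ query cells. Put the at most $n/\sqrt T$ sites that exceed $\sqrt T$ times the average into one canonical set, and delete their types from the graph.

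We delete the remaining edges in rounds. Call a part \emph{heavy} if it is incident to more than a $3\sqrt T/M$ fraction of the current edges. The heavy parts on either side contain at most a $1/\sqrt T$ fraction of that side.
\begin{itemize}
\item If the heavy site parts carry at least a quarter of the edges, make their regions a canonical set and delete these edges.
\item Otherwise, if the heavy query parts carry at least a quarter of the edges, abandon their queries and delete these edges.
\item Otherwise, take the uniform distribution on the edges that avoid heavy parts. Every part has probability at most $6\sqrt T/M$. So the probabilities in (S1) and (S2) are $O(TM^{-c})\le T^{-11}$, and (S3) follows from (S2) and genericity. Apply Theorem~\ref{thm:label}, weighting each site type by its share of $P$. Make each label class of sites a canonical set, and delete the edges whose ends have equal labels.
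\end{itemize}
There are $O(T^{6\eps}\log T)$ rounds. In each round, a region enters at most one canonical set, and a query needs at most one. Queries are abandoned in $O(\log T)$ rounds, so the abandoned weight is $O(T^{-1/2}\log T)\le1/2$.

\emph{Step 2: serving all of $Q$.} Say that a cover from Step 1 \emph{accepts} a query if, for some query cell containing it, the resulting type is present and was not abandoned. Accepted queries are served. By the minimax theorem, some distribution on these covers accepts every query of $Q$ with probability at least $1/2$.

Acceptance is determined by $O(M)$ constant-complexity conditions on the query. So any $r$ covers induce $(rM)^{O(1)}$ acceptance patterns, and the set system that the queries define on the covers has VC-dimension $O(\log M)$. By the $\eps$-net theorem~\cite{HW}, $O(\log M)$ covers together accept all of $Q$.

Take the common refinement of their regions, and keep all their canonical sets. Since $O(T^{6\eps}\log^2T)\le T^{7\eps}$, the result satisfies (C1) and (C2) and serves $Q$. The number and complexity of its regions are bounded independently of $P$ and $Q$.

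\emph{Step 3: serving all shallow queries.} Now let $P$ be arbitrary, and let $q_1,q_2,\dots$ be dense among its shallow queries. For each $i$, move $P$ and $q_1,\dots,q_i$ by at most $1/i$ to a generic position $P_i,Q_i$, without creating new meeting pairs. This can be done by first increasing slightly the last coordinates of the queries. Apply Step 2 to $P_i$ and $Q_i$. Clip the regions to a fixed cube that contains all the sets $P_i$, and take closures.

Along a subsequence, the assignment and the canonical sets are constant, and every region converges in the Hausdorff metric. The limit regions have bounded complexity and contain their assigned sites.

Let $q$ be shallow, and choose $q^{(i)}\in Q_i$ tending to $q$. Meeting is an open condition. So, for large $i$ in the subsequence, $q^{(i)}$ meets the $i$-th version of every region that $q$ meets. As $q^{(i)}$ is served, so is $q$.
\end{proof}

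\section{Dynamic Data Structures for Proximity Queries}\label{sec:ds}

\subsection{The local problem}

We first maintain a set $P$ of $n$ sites under deletions. A query asks for a site that meets it, if there is one.

\paragraph{Data structure.}
Fix $\eps$, a large $T$, and $M,b_1$ as in Theorem~\ref{thm:cover}. Let $M'$ be a much larger constant. If $n\le M'$, we store $P$ in a list.

Otherwise, apply the partition theorem with parameter $M'$, for queries and for sets of complexity $b_1$. Let $A$ contain one site from each part. Compute a cover of $A$ as in Theorem~\ref{thm:cover}. Its existence is a first-order statement over the reals of constant size, so a cover can be found in constant time.

Call a part \emph{exceptional} if its cell is crossed by some region. For $M'$ large, the exceptional parts contain at most $n/\sqrt T$ sites in total. They form one child of the root. Every other part lies inside the region to which its representative is assigned. For each canonical set, we create a child containing the non-exceptional parts assigned to its regions. We build the structure recursively on each child.

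A child has at most $3n/\sqrt T$ sites, and a site belongs to at most $T^{7\eps}+1$ children. For large $T$, the depth is at most $1+3\log_Tn$. Hence a site is stored at $O(n^{22\eps})$ nodes, and the storage and construction time are $O(n^{1+22\eps})$.

\paragraph{Query procedure.}
If the query meets every point of some cell of the partition, we return an undeleted site of that part. The deletion procedure guarantees that one exists.

Otherwise, the query meets only $O((M')^{1-c})$ cells, for some $c>0$. It therefore meets fewer than $|A|/M$ sites of $A$, and is served. In constant time we find at most $T^{7\eps}$ canonical sets that contain all the regions it meets. We recurse in their children and in the exceptional child. A query visits $O(n^{22\eps})$ nodes.

\paragraph{Deletion procedure.}
We remove the site from all the nodes that store it. A node built on $n'$ sites is rebuilt, with its subtree, after $n'/(2M')$ deletions, so no part ever becomes empty. Rebuilding costs $O(n^{22\eps})$ amortized time per deletion and node. The amortized deletion time is thus $O^*(1)$.

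\subsection{Proof of Theorem~\ref{thm:main}}

Consider a point of $\partial K$. In suitable linear coordinates $(u,a)$, the interior of $K$ is given near this point by $a+g_0(u)<0$, where $g_0$ has Hessian $I$ at the point. Multiply the second-order Taylor remainder of $g_0$ by a semi-algebraic $C^2$ cutoff function of small support. This yields a function $g$ as in Section~\ref{sec:tracks} that agrees with $g_0$ near the point.

By compactness, $K$ is covered by $O(1)$ parallelepipeds $\Pi$. Each of them either lies in the interior of $K$, or meets that interior in the set $\{a+g(u)<0\}\cap\Pi$, for its own coordinates and its own $g$.

Consider the decision problem of finding a member $K(c,\rho)\in\K$ with $\|c-c'\|_K<\rho+\sigma$, for given $c'$ and $\sigma$. For a fixed $\Pi$, the conditions $\rho+\sigma>0$ and $c-c'\in(\rho+\sigma)\Pi$ amount to seven comparisons, each between a function of $(c,\rho)$ and a function of $(c',\sigma)$. A range tree represents the members that satisfy them as a union of polylogarithmically many stored subsets. Each member belongs to polylogarithmically many such subsets.

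If $\Pi$ lies in the interior of $K$, any member of these subsets is an answer. Otherwise, consider one subset, and let $\rho_0$ be the smallest size in it. Write $c=(u,a)$ and $c'=(v,-b)$. Within the subset, the required inequality says exactly that the site $(u,\rho-\rho_0,a)$ meets the query $(v,\sigma+\rho_0,b)$. So we store each subset in the structure of the previous subsection.

This solves the decision problem, with deletions, within the claimed bounds. Insertions are added by the logarithmic method~\cite{BS}. The decision procedure runs in polylogarithmically many parallel steps, and it depends on $\sigma$ only through the signs of polynomials of constant degree. Parametric search~\cite{AM93} therefore finds a member minimizing $\|c-c'\|_K-\rho$, at an extra polylogarithmic factor. This is the nearest neighbor of the query, and its distance decides whether there is an intersection.\qed

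\section{Graph Searching and Related Problems}

We prove Theorem~\ref{thm:graph}, using the same reductions as~\cite{AKS}.

\paragraph{Breadth-first and depth-first search.}
Keep the unvisited homothets in the structure of Theorem~\ref{thm:main}. To advance from a homothet, ask for an unvisited one that intersects it, and delete the answer. Every query either visits a new vertex or finishes an old one. So there are $O(n)$ operations, taking $O^*(n)$ time in total.

\paragraph{Minimum spanning forests.}
Run Prim's algorithm on the complete graph. By Corollary~\ref{cor:bcp}, the closest pair between the visited and the unvisited points is maintained in $O^*(n)$ total time. Removing the edges longer than $r_0$ from the resulting tree leaves a minimum spanning forest of the proximity graph.

\paragraph{Shortest paths.}
Give each settled point $x$ the size $-\omega(x)$, where $\omega(x)$ is its distance from the source. Give each unsettled point the size $0$. The closest pair $(x,y)$ between the two sets minimizes $\omega(x)+\|x-y\|_K$.

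If $\|x-y\|_K\le r_0$, settle $y$ with parent $x$, as in Dijkstra's algorithm. Otherwise $x$ has no unsettled neighbor, because $y$ is the unsettled point nearest to it, and we discard $x$. Every point is settled at most once and discarded at most once. By Corollary~\ref{cor:bcp}, the total time is $O^*(n)$.\qed

\end{document}
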